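# Lagrangian mean curvature flow with surgery in Gibbons–Hawking spaces, with no bound on the Lagrangian angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lotay and Oliveira proved the circle-invariant Thomas–Yau conjecture for Lagrangians that are almost calibrated and flow stable. We remove both hypotheses by allowing the surgeries proposed by Joyce, which we show are necessary. The flow of every embedded invariant Lagrangian sphere exists for all time with finitely many surgeries. It converges to a chain of special Lagrangians that depends only on the invariant Hamiltonian isotopy class. It converges smoothly to a single special Lagrangian sphere exactly when the class is stable.

## 1. Introduction

Let $X$ be an ALE or ALF Gibbons–Hawking space, with moment map $\mu:X\to\mathbb R^3$ and potential $\phi=m_0+\sum_i(2|x-p_i|)^{-1}$. We use the Kähler form $\omega_3$ and the holomorphic volume form $\omega_1+i\omega_2$.

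By [LO1, §5], a compact, connected, embedded, circle-invariant Lagrangian of zero Maslov class is a sphere $L_0=\mu^{-1}(\gamma_0)$. Here $\gamma_0$ is a simple arc in a plane $\{\mu_3=\text{const}\}\cong\mathbb C$. Let $S$ be the set of centres $p_i$ in this plane. The arc joins two points $p\ne q$ of $S$ and meets no others. The Lagrangian angle $\theta$ is the tangent angle of $\gamma_0$, and area is $2\pi$ times length.

The sphere $L_0$ is *almost calibrated* if $\operatorname{osc}\theta<\pi$. It is *stable* if $\gamma_0$ is isotopic through such arcs to the segment $[p,q]$. By [LO1, Theorem 1.1], this is the invariant form of Thomas's stability.

### Previous results

- Lotay–Oliveira [LO1, Theorem 1.2] proved that the flow exists for all time and converges smoothly if $L_0$ is almost calibrated and *flow stable*. Flow stability is the Thomas–Yau restriction [TY] on the area or the angle range of $L_0$.
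- The strongest previous convergence theorem in this setting is [LO2, Theorem 1.4]. An almost calibrated $L_0$ flows through finitely many neck pinches to some chain of special Lagrangians. The phases are shown to be ordered when $\theta$ is a perfect Morse function. Lee–Tsai [LT] refined the description of the infinite-time singularities.
- Neves [N2] showed that singularities occur in every Hamiltonian isotopy class. Joyce [J] conjectured that the flow can be continued by pinching necks, opening necks and collapsing Whitney spheres. Begley–Moore [BM] constructed neck openings for short time.
- Székelyhidi [Sz] constructed neck pinches in the class of a special Lagrangian in a compact Calabi–Yau surface. He poses the problem of proving convergence after the neck is reopened.

### New results

Let $\hat P$ be the metric completion of the universal cover of $\mathbb C\setminus S$. The added points are cone points of infinite angle. The space $\hat P$ is a simply connected Euclidean complex with finitely many cell shapes that satisfies the link condition, so it is CAT(0) [BH, II.5].

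A lift of $\gamma_0$ joins two cone points $\hat p,\hat q$. Let $\Pi$ be the unique geodesic between them. Its projection is the polygon obtained by pulling $\gamma_0$ tight. Let $L_\infty$ be the sum of the special Lagrangian spheres over its edges. It depends only on the isotopy class of $\gamma_0$.

**Theorem A.** *Let $L_0\subset X$ be any compact, connected, embedded, circle-invariant Lagrangian of zero Maslov class. There are invariant Lagrangians $(L_t)_{t\ge0}$ and finitely many surgery times with the following properties.*

1. *$L_t$ is continuous in $t$ as a varifold and as a current. It is a smooth graded Lagrangian mean curvature flow, except at fixed points of the circle action at surgery times. At all other times it is a finite union of immersed spheres, embedded except for transverse intersections at fixed points.*
2. *Each $L_t$ is a limit of embedded invariant spheres Hamiltonian isotopic to $L_0$.*
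3. *Each surgery is an opening or a pinch. At an opening, some transverse intersections are replaced by necks. At a pinch, each sphere that becomes singular either is a Whitney sphere shrinking to a point, or has a Lawlor neck as a $C^1_{\rm loc}$ blow-up limit at each singular point.*
4. *As $t\to\infty$, $L_t\to L_\infty$ as varifolds and currents, and the area tends to its infimum over the invariant Hamiltonian isotopy class. If no three points of $S$ are collinear, each sphere converges smoothly.*
5. *$L_0$ is stable if and only if $L_t$ is eventually a single embedded sphere that converges smoothly to a special Lagrangian. The limit is then Hamiltonian isotopic to $L_0$.*

The flow is the classical one until its first singularity. So under the hypotheses of [LO1, Theorem 1.2] it has no surgeries. The next result shows that surgery is needed in general, and that Theorem A is new even for almost calibrated spheres.

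**Proposition B.**

*(a) Suppose $[p,q]$ contains no other centre. For every $\varepsilon>0$ there is a stable $L_0$ with $\operatorname{osc}\theta<\pi+\varepsilon$ whose flow becomes singular.*

*(b) Suppose $S$ is not contained in a line. There is a stable, almost calibrated $L_0$ whose flow pinches and, if no neck is opened, does not converge to the special Lagrangian in its class.*

Necks are opened according to an explicit rule (§5). We do not claim that the flow is unique, but its limit is independent of all choices. Tight polygons correspond to Harder–Narasimhan decompositions in the associated category (see [Th]), although we do not use this.

## 2. Preliminaries

### 2.1 The flow of arcs

Put $a=1/\phi$ on $\mathbb C$. In polar coordinates $(r,\psi)$ about $z\in S$ we have $a=2r/(1+2rh)$ with $h$ smooth. Fix $r_0$ so that the closed discs $\overline{D}_{r_0}(z)$, $z\in S$, are disjoint and $a\ge r$ on them.

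Near the fixed point over $z$, the space $X$ has a standard chart $(w_1,w_2)\in\mathbb C^2$. The circle acts with weights $(1,-1)$, and the metric is smooth and Euclidean at the origin. The preimage of our plane is $\{|w_1|=|w_2|\}$, on which $\mu=z+w_1w_2$. In this model, the preimage of a line missing $z$ is a Lawlor neck.

An *arc* is a $C^1$ immersion $[0,1]\to\mathbb C$ of finite total curvature, with endpoints in $S$, that restricts to a smooth injection $(0,1)\to\mathbb C\setminus S$. The endpoints may coincide. The short initial and final pieces are its *ends*. The arc is *smooth* if it is smooth on $[0,1]$.

An equivariantly immersed disc has the form $w\mapsto(wf_1(|w|^2),\bar wf_2(|w|^2))$. So an arc is smooth exactly when the Lagrangian sphere over it is smoothly immersed. The mean curvature flow of this sphere stays invariant and Lagrangian. By [LO1, Proposition 4.5] it projects to
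$$\partial_t\gamma=a\gamma_{ss},\qquad \partial_t\theta=(a\kappa)_s=\Delta\theta,\qquad \partial_t\,ds=-a\kappa^2ds, \tag{1}$$
where $s$ is Euclidean arclength and $\kappa=\theta_s$.

While the sphere is smooth, the endpoints are fixed. Interior points miss $S$, because an immersion cannot collapse an orbit. The maximum principle applies to $\theta$ and to linear functions of $\gamma$. In particular all our curves stay in a fixed compact convex set, on which constants may depend.

A graph $y=u(x,t)$ evolves by
$$u_t=\frac{a(x,u)\,u_{xx}}{1+u_x^2}. \tag{2}$$
Away from $S$, a slope bound gives interior estimates of all orders [LSU].

We use three standard facts about mean curvature flow. Embed the relevant compact part of $X$ isometrically in a Euclidean space, and let $\Phi$ be a two-dimensional backward heat kernel.

- **Monotonicity** [H1, W]. For $f\ge0$ on a closed flow, $\frac d{dt}\int f\Phi\le\int(\partial_tf-\Delta f+Cf)\Phi$. This bounds area ratios. With a cutoff, it also defines Gaussian densities for flows that are proper in a ball.
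- **White's theorem** [W]. There is $\varepsilon_W>0$ such that a smooth proper flow with density less than $1+\varepsilon_W$ at $(x,T)$ has bounded curvature near $(x,T)$. If all density ratios up to a fixed scale in a fixed parabolic ball are less than $1+\varepsilon_W$, then the curvature and its derivatives satisfy uniform interior bounds.
- **Pseudolocality** [CY, §7]; see also [INS]. Suppose that in a fixed ball the initial surface is a single graph with small slope and bounded derivatives. Then, while it exists and for a definite time, the flow is a single graph with bounded derivatives in a smaller ball. The time and the bounds depend only on these data.

**Lemma 1.** *Suppose two local sheets of solutions of (1) are weakly ordered for $t\le t_1$. Suppose that at time $t_1$ they touch at a point outside $S$, or are ends of smooth arcs with the same centre and direction. Then they coincide nearby for $t\le t_1$ close to $t_1$.*

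*Proof.* Outside $S$, apply the strong maximum principle to (2).

A smooth end is a polar graph $\psi(r,t)$, smooth up to $r=0$, with $\theta=\psi+\arctan(r\psi_r)$. Equation (1) becomes
$$\psi_t=\frac ar\cdot\frac{r\psi_{rr}+2\psi_r+r^2\psi_r^3}{1+r^2\psi_r^2},$$
and $a/r$ is a smooth positive function of $(r,\psi)$. The difference $w$ of two solutions therefore satisfies
$$w_t=A(rw_{rr}+2w_r)+Brw_r+Cw,$$
with bounded coefficients and $A$ bounded below by a positive constant. Put $r=|\xi|^2$ with $\xi\in\mathbb R^4$. Then $\Delta_\xi w=4(rw_{rr}+2w_r)$ and $\xi\cdot\nabla w=2rw_r$. So the strong maximum principle applies at $\xi=0$. ∎

**Lemma 2.** *There are $\varepsilon_0,\rho_0>0$ with the following property. Let $\rho\le\rho_0$. Suppose a smooth flow of arcs has $\operatorname{osc}\theta\le\varepsilon_0$ on an end of length $\rho$, at each time in $[t_1,t_2)$. Then over the end of length $\rho/4$, the curvature of the sphere and its derivatives are bounded in terms of $\rho$ and a positive lower bound for $t-t_1$.*

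*Proof.* At a given time, put the centre at $0$ and rotate so that $|\theta|\le\varepsilon_0$ on the end. Put $\zeta=\sqrt\gamma$. Both $\arg\zeta$ and $\arg\zeta_s$ are $O(\varepsilon_0)$. Hence the disc $\{(e^{i\vartheta}\zeta,e^{-i\vartheta}\zeta)\}$ is a graph over the plane $\{(w,\bar w)\}$ with Lipschitz constant $O(\varepsilon_0)$. The metric is nearly Euclidean when $\rho_0$ is small. So the density ratios of this disc at small scales are less than $1+\varepsilon_W$, and White's theorem applies. ∎

### 2.2 Chains

Consider a path $\Gamma$ in $\hat P$ from $\hat p$ to $\hat q$ whose projection is a concatenation of $n$ arcs with disjoint interiors. We also write $\Gamma$ for the projection. The $n-1$ junctions are the *nodes*.

At a cone point the polar angle $\psi$ is real-valued. The *angle* of a node is $\alpha=|\psi_+-\psi_-|$, where $\psi_\pm$ are the limiting polar angles of its two ends. For small $r$, let $I(r)\subset\hat P$ be the circular arc of radius $r$ that joins these ends.

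We call $\Gamma$ a *chain* if it satisfies the following non-crossing condition.

> **(NC)** For small $r$, the arcs $I(r)$ project to embedded arcs in $\mathbb C$. Any two of these are nested or disjoint. None meets the first or last end of $\Gamma$.

The condition does not depend on the small radius $r$, because the ends are disjoint polar graphs.

A chain is *regular* if its arcs are smooth and the ends at each centre have distinct directions. The spheres over a regular chain meet transversally, and only at fixed points.

To *round* a chain, replace the two ends at each node, inside some small radius $r$, by $I(r)$. Use smaller radii for larger intervals, and then smooth. By (NC) the result is a simple arc. It lifts to a path from $\hat p$ to $\hat q$, so it is homotopic to $\gamma_0$, and hence isotopic to it [FM, §1.2]. Its sphere is therefore Hamiltonian isotopic to $L_0$ [LO1, §5]. Letting the radii tend to zero shows that the Lagrangian over any chain has property 2 of Theorem A.

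We attach three quantities to a chain:

- its length $\ell$;
- the sum $k$ of the total curvatures $\int|\kappa|\,ds$ of its arcs;
- the number $K$, equal to $k$ plus the planar exterior angles, in $[0,\pi]$, at the nodes.

Thus $K$ is the total variation of the unit tangent of the projected path. An arc with equal endpoints has $\operatorname{osc}\theta\ge\pi$. So if $d_S$ is the least distance between centres,
$$n\le \ell/d_S+K/\pi. \tag{3}$$

Unless stated otherwise, paths are parametrised at constant speed by $\sigma\in[0,1]$.

**Lemma 3.** *Flow each arc of a regular chain by (1). While the spheres are smooth, $\Gamma_t$ is a regular chain. The quantities $\ell,k,K$ are non-increasing, as are the length, total curvature and $\operatorname{osc}\theta$ of each arc. For $t<t'$ and $\Lambda=\ell(t)-\ell(t')$,*
$$\int_0^1 d_{\hat P}(\Gamma_t(\sigma),\Gamma_{t'}(\sigma))\,d\sigma\le C\sqrt{(t'-t)\Lambda}+\Lambda. \tag{4}$$
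*The same estimate holds for a single arc whose length is bounded below.*

*Proof.* Regularity is an open condition, and Lemma 1 excludes a first time at which it fails. Condition (NC) persists by continuity. Length and $\operatorname{osc}\theta$ are monotone by (1).

On each arc, $V=a\kappa$ is smooth and vanishes at both endpoints. For almost every $t$,
$$\frac d{dt}\int|\kappa|\,ds=\int\operatorname{sgn}(V)V_{ss}\,ds.$$
A component $(s_1,s_2)$ of $\{V\neq0\}$ contributes $-|V_s(s_1)|-|V_s(s_2)|$. Since $V_s=\partial_t\theta$, the derivative is at most $-|\partial_t\theta(0)|-|\partial_t\theta(1)|$. This compensates for any growth of the exterior angles, so $k$ and $K$ are non-increasing.

At fixed $\sigma$ the velocity is $a\gamma_{ss}+b\gamma_s$, where $b=\sigma\ell'+\int_0^{\sigma\ell}a\kappa^2ds$. Since $\ell'=-\int a\kappa^2ds$, we have
$$|b|\le|\ell'|,\qquad \int_0^1a|\kappa|\,d\sigma\le\big(|\ell'|\max a/\ell\big)^{1/2}. \tag{5}$$
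For a chain, $\ell\ge|p-q|$. Integrating in time gives (4). ∎

The paths are uniformly Lipschitz, so the left side of (4) controls the square of their uniform distance. By Cauchy–Schwarz, (4) can be summed over consecutive time intervals.

## 3. Pinches

Let a regular chain flow on a maximal interval $[0,T)$ with $T<\infty$. By (4), $\Gamma_t$ converges uniformly in $\hat P$ to a path $\Gamma_T$. Each arc converges too, possibly to a point.

The unit tangents have bounded variation, so they converge in $L^1$. Hence $\Gamma_T$ has constant speed $\lim\ell(t)$ and has one-sided tangents everywhere. It follows that $\Gamma_T$ meets $S$ at only finitely many parameter values.

To control the flow away from $S$, we localise Huisken's distance comparison [H2].

**Lemma 4.** *Let $\gamma$ be one of the flowing arcs and let $z_0\notin S$. For parameters $u,v$, let $d$ be the distance and $l$ the arclength between $\gamma(u)$ and $\gamma(v)$. There is $c>0$ such that $d\ge cl$ for all $v$, whenever $\gamma(u)$ is near $z_0$ and $t$ is near $T$.*

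*Proof.* Use the parametrisation with normal velocity, and take $z_0=0$. Choose $\rho$ so that $\overline{D}_{2\rho}$ misses $S$ and $a_{\max}\le\frac32a_{\min}$ on it. Put
$$f=\rho^2-|\gamma(u,t)|^2-M(t-t_0).$$
The constant $M$ will depend only on $\rho$ and $a$. Choose $t_0<T$ with $M(T-t_0)\le\rho^2/4$. It suffices to bound $d/(lf^3)$ below on $\{f>0,\ t\ge t_0\}$.

Extend $d/l$ by $1$ on the diagonal. On compact time intervals, $d/(lf^3)$ is positive and tends to infinity as $f\to0$. Suppose it first reaches a very small value $\epsilon$ at $(u,v,t)$. Then $t>t_0$, $u\neq v$ and $\gamma(v)\in D_{2\rho}$. We may assume $u<v$. The function $Z=d-\epsilon f^3l$ has a first zero here.

Use arclength coordinates at this time, and put $g=3f_s/f$. Let $\beta_u,\beta_v$ be the angles between the two tangents and the chord. The equations $Z_u=Z_v=0$ give
$$\cos\beta_v=\epsilon f^3,\qquad \cos\beta_u=\epsilon f^3-dg.$$
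Both cosines are $O(\epsilon f^2)$, and they differ by $O(d/f)$. So for small $\epsilon$,
$$\big||\sin\beta_u|-|\sin\beta_v|\big|\le d.$$

Choose $e=\pm1$ so that the components of $\gamma_s(u)$ and $e\gamma_s(v)$ normal to the chord have the same sign. Let $D=\sqrt{a_u}\,\partial_u+e\sqrt{a_v}\,\partial_v$, where $a_u,a_v$ are the values of $a$ at the two points, treated as constants. By (1),
$$(\partial_t-D^2)d=-\frac{\big(\sqrt{a_v}|\sin\beta_v|-\sqrt{a_u}|\sin\beta_u|\big)^2}{d}\ge-Cd.$$
Also $\partial_tf-af_{ss}=2a-M$, $\partial_tl=-\int_u^va\kappa^2ds$ and $D^2l=0$. Therefore
$$0\ge\frac{(\partial_t-D^2)Z}{d}\ge-C+\frac{3(M-2a_u)}f+\Big[\frac23a_ug^2+\frac1l\int_u^va\kappa^2ds+2\sqrt{a_u}\,g\,\frac{Dl}{l}\Big],$$
where $Dl=e\sqrt{a_v}-\sqrt{a_u}$.

If $e=1$ or $l\ge\rho$, then $|Dl|\le Cl$. The bracket is then at least $-C/f$.

If $e=-1$ and $l<\rho$, the subarc lies in $D_{2\rho}$ and its end tangents are almost opposite. So $\int_u^v|\kappa|\,ds\ge3$, and $\int_u^v a\kappa^2ds\ge9a_{\min}/l$. With $Y=\sqrt{a_u}|g|$, the bracket is at least
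$$\tfrac23Y^2+9a_{\min}l^{-2}-4\sqrt{a_{\max}}\,Yl^{-1}.$$
This is nonnegative, because $16a_{\max}\le24a_{\min}$.

In both cases $0\ge-C+(3M-C)/f$, where $C$ depends only on $\rho$ and $a$. Since $f\le\rho^2$, this is false for large $M$. ∎

The next proof uses Neves's idea [N1] of applying monotonicity to $\theta^2$.

**Lemma 5.** *Let $\gamma_t$ be one of the flowing arcs, with limit $\gamma_T$.*

*(a) The curvature of its sphere stays bounded over a neighbourhood of each $z\notin S$.*

*(b) Suppose $\gamma_T$ is nonconstant and $\gamma_T(\sigma_0)=z\in S$. Let $J$ be a small closed interval neighbourhood of $\sigma_0$ in $[0,1]$, and suppose the curvature over $J$ is unbounded. Then for some $t_j\to T$ and $r_j\to0$, subarcs of $(\gamma_{t_j}(J)-z)/r_j$ converge in $C^1_{\rm loc}$ to a line missing $0$. If $\sigma_0\in\{0,1\}$, then also $\liminf_j\operatorname{osc}_J\theta(\cdot,t_j)\ge\pi$.*

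*Proof.* Centre $\Phi$ at time $T$ and at a point over $z$. The function $\theta$ is bounded and $(\partial_t-\Delta)\theta^2=-2a\kappa^2$. So monotonicity gives $\int^T\!\int a\kappa^2\Phi\,dt<\infty$. Hence there are $t_j\to T$ such that, with $\tau_j=T-t_j$,
$$\tau_j\int a\kappa^2\Phi\to0\quad\text{at time }t_j. \tag{6}$$

(a) Rescale the plane about $z$ by $\tau_j^{-1/2}$. By (6), the rescaled curves have $\int\kappa^2ds\to0$ on bounded sets. By Lemma 4, their points in any fixed disc lie on a single subarc of bounded length. So a subsequence converges to one line with multiplicity one, or to the empty set. The rescaled surfaces then converge to at most one plane. The density is at most $1$, and White's theorem applies.

(b) For $t$ near $T$, the surface $\Sigma_t$ over $J$ is a proper smooth flow in a fixed small ball about the fixed point. By (6), for every $R$,
$$\int_{\gamma_{t_j}\cap D_{R\tau_j}(z)}r\kappa^2ds\to0. \tag{7}$$
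The integral of $r\kappa^2$ is scale invariant.

Suppose that for some $R$, along a subsequence, $r$ has an interior local minimum $r_j\le R\tau_j$ on $J$. Rescale by $1/r_j$ and parametrise by arclength from that point. By (7), on bounded parameter intervals the tangent is almost constant as long as the curve stays outside $D_{1/2}$. So a subsequence converges in $C^1_{\rm loc}$ to a tangent line of the unit circle, as required.

Otherwise, for each $R$ and large $j$, the set $\gamma_{t_j}(J)\cap D_{R\tau_j}(z)$ is empty or is a single end on which $r$ is monotone. Rescale by $1/\tau_j$. Since total curvature is bounded, any limit of these ends is a unit speed curve from $0$ on which $r$ is nondecreasing. By (7) it is a ray. So $\Sigma_t$ has density at most $1$. By White's theorem and (a) its curvature is bounded, contrary to the hypothesis.

Finally let $\sigma_0\in\{0,1\}$. If $\operatorname{osc}_J\theta<\pi$, integrating the tangent from the endpoint gives $\operatorname{osc}_J\arg(\gamma-z)\le\operatorname{osc}_J\theta$. Along the limiting line the argument varies by $\pi$. This proves the last claim. ∎

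**Proposition 6.** *$\Gamma_T$ is a chain, and $\Gamma_t\to\Gamma_T$ smoothly away from $S$. Neither $K$ nor the largest value of $\operatorname{osc}\theta$ on an arc increases in the limit. The quantity $Q=k-\frac\pi2n$ drops by at least $\pi/2$.*

*Proof.* Smooth convergence follows from Lemma 5(a). By Lemma 1, the pieces of $\Gamma_T$ between visits to $S$ are arcs with disjoint interiors. The claims about $K$ and $\operatorname{osc}\theta$ follow from the convergence of the tangents.

To check (NC), fix a small $r$, take $t$ close to $T$, and round $\Gamma_t$ at radii much smaller than $r$. The result meets $\overline D_r(z)$ in disjoint simple arcs. There is one for each node of $\Gamma_T$ over $z$, and one more, ending at $z$, if $z\in\{p,q\}$.

An arc of the first kind cuts off a region that does not contain $z$. In the punctured disc it is homotopic to the circular side of that region. So this side is the projection of $I(r)$, up to a small motion of its endpoints. The regions are nested or disjoint, and an arc ending at $z$ cannot enter them. This proves (NC).

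Suppose a given arc converges to a union of $n'$ arcs. Its total curvature does not increase in the limit. There are three cases.

- If $n'\ge2$, its contribution to $Q$ drops by at least $\pi/2$.
- If $n'=0$, it is a loop shrinking to a point, so its sphere is a Whitney sphere. Total curvature at least $\pi$ disappears, and the drop is again at least $\pi/2$.
- If $n'=1$ and the sphere becomes singular, Lemma 5 shows that total curvature at least $\pi$ concentrates at an endpoint. It is lost in the limit.

At least one sphere becomes singular, which proves the last claim. ∎

## 4. Restarting the flow and opening necks

Since $S$ is finite, we can fix $\delta\in(0,1)$ such that
$$\text{no angle formed by three centres lies in }[\pi-\delta,\pi). \tag{8}$$
Put $\lambda=\frac12\tan(\delta/4)$ and $c_*=\lambda^2/(4+4\lambda^2)$.

Although $a$ vanishes at a centre, a curve lying in a convex sector there leaves the centre at a definite speed.

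**Lemma 7.** *Place a centre at the origin. Let $C_t\subset D_{r_0}$, $t\in[0,t_1]$, be a continuous family of compact paths. For $0<t<t_1$, suppose they miss the origin and are subarcs of a smooth solution of (1). Suppose $C_0\subset\{y\ge2\lambda|x|\}$, and that the endpoints of $C_t$ satisfy $y>2\lambda|x|+c_*t$. Then $y\ge c_*t$ on $C_t$.*

*Proof.* The maximum principle for linear functions gives $y\ge2\lambda|x|$ on $C_t$. So $y>\lambda|x|$ for $0<t<t_1$. Define
$$v(x,\tau)=\begin{cases}c_*\tau+\dfrac{\lambda^2x^2}{4c_*\tau},&|x|<2c_*\tau/\lambda,\\[1ex] \lambda|x|,&\text{otherwise.}\end{cases}$$
Then $c_*\tau\le v\le\lambda|x|+c_*\tau$.

Fix a small $t_0>0$ and put $\tau=t-t_0$. At $\tau=0$ the curve lies strictly above the graph of $v$. A first contact before time $t_1$ must be at an interior point, on the parabolic part. There the curve is a graph $u$ with $u_t\le v_\tau\le c_*$, $|u_x|\le\lambda$ and $u_{xx}\ge v_{xx}$. But $a\ge r\ge c_*\tau$ at this point, so (2) gives
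$$u_t\ge\frac{c_*\tau}{1+\lambda^2}\cdot\frac{\lambda^2}{2c_*\tau}=2c_*.$$
This is a contradiction. Now let $t_0\to0$. ∎

**Proposition 8.** *Let $\Gamma$ be a chain. Let $\mathcal N$ be empty or, if $\Gamma$ is regular, the set of all nodes with $\alpha\le\pi-\delta$. Then there is a flow of regular chains $\Gamma_t$, $0<t\le\tau_0$, whose nodes correspond to the nodes of $\Gamma$ outside $\mathcal N$. It has the following properties.*

- *As $t\to0$, $\Gamma_t\to\Gamma$ uniformly, smoothly away from $S$, and in length.*
- *$\ell$ and $K$ do not exceed their values on $\Gamma$.*
- *If $\mathcal N$ is empty, the same holds for $k$ and for $\operatorname{osc}\theta$ on each arc.*

*Proof.* **Approximation.** We construct regular chains $\Gamma^j$ that agree with $\Gamma$ outside discs about $S$ whose radii tend to zero.

If $\mathcal N$ is empty, replace each end inside such a disc by the radius with the same endpoints, and smooth the new corner. The directions are distinct because the ends of $\Gamma$ are disjoint.

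If $\mathcal N$ is not empty, cut off each node in $\mathcal N$ by the chord joining its two ends at a small radius, and smooth the corners. By (NC), any end inside the sector of such a node belongs to a node of smaller angle, which is also in $\mathcal N$. Use much smaller radii for larger angles. Then no crossings are created, and (NC) persists.

In both cases the quantities in the statement increase by at most $o(1)$. Let $\Gamma^j_t$, $t\in[0,T_j)$, be the maximal flows, parametrised with normal velocity.

**Uniform estimates.** Take $\varepsilon>0$ less than one tenth of $\varepsilon_0$, of $\delta$, and of the angle of every node in $\mathcal N$. Choose a small $\rho$ so that $\Gamma$ meets the discs $\overline D_{3\rho}(z)$ only in its ends, with $\operatorname{osc}\theta<\varepsilon$ on each.

Let $E$ be the parameter set on which $\Gamma$ lies outside the discs $D_{\rho/2}(z)$. By pseudolocality there is $\tau_0>0$, independent of $j$, such that $\Gamma^j_t|_E$ has uniformly bounded derivatives for $t\le\tau_0$, $t<T_j$. Decreasing $\tau_0$ makes it as $C^1$-close to $\Gamma|_E$ as we wish.

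Call a maximal parameter interval on which $\Gamma^j$ lies in some $\overline D_\rho(z)$ a *piece*. Its outer endpoints lie in the interior of $E$. By the maximum principle, each piece stays in $D_{2\rho}(z)$, and on it $\theta$ stays within $\varepsilon$ of its initial range. There are two kinds of pieces.

- A piece that ends at a centre is controlled near the centre by Lemma 2. Elsewhere it is controlled by the interior estimates for (2).
- For a piece that comes from a node in $\mathcal N$, take the bisector of the sector as the positive $y$-axis. Its tangent stays within $(\pi-\alpha)/2+3\varepsilon<\pi/2$ of the horizontal, so it is a graph of bounded slope. After decreasing $\tau_0$, Lemma 7 gives $y\ge c_*t$. So (2) is uniformly parabolic when $t$ is bounded away from zero.

The spheres therefore have uniform curvature and derivative bounds when $t$ is bounded away from zero. Hence $T_j>\tau_0$, and a subsequence converges smoothly to a flow $\Gamma_t$ on $(0,\tau_0]$. The interiors of its arcs miss $S$.

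**The limit is a regular chain.** Fix $t>0$. Consider the interior points of an arc at which the projected path $\Gamma_t$ is not injective. This set is closed, because the arcs are immersed. It is open by Lemma 1, because limits of disjoint sheets are weakly ordered. It omits the points outside the discs $\overline D_{2\rho}(z)$, and every arc has such points. So the set is empty.

Lemma 1 now shows that the ends at each centre have distinct directions. Condition (NC) then passes to the limit.

**Initial data.** The stated inequalities follow from Lemma 3. Applying pseudolocality with arbitrarily small $\rho$ shows that $\Gamma_t\to\Gamma$ smoothly away from $S$. Hence $\liminf_{t\to0}\ell(\Gamma_t)\ge\ell(\Gamma)$, and the lengths converge. Estimate (4) passes to the limit in $j$ and gives uniform convergence. ∎

## 5. Proof of Theorem A

### 5.1 Construction

Let $\ell_0$ and $K_0$ be the length and total curvature of $\gamma_0$. They bound $\ell$ and $K$ throughout the construction. So (3) gives a uniform bound $n\le N$.

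Start from a regular chain and flow. At each pinch, take the limit by Proposition 6 and restart by Proposition 8 with $\mathcal N$ empty. The quantity $Q\in[-\pi N/2,K_0]$ never increases, and it drops by at least $\pi/2$ at each pinch. So this flow exists for all time and has at most $N_1=N+2K_0/\pi$ pinches.

We add openings by the following rule.

> Fix any $\tau>0$ and put $t_0=0$. Given the flow just after $t_i$, continue it as above. Choose any $t_{i+1}\ge t_i+\tau$ that is not a pinch time. At time $t_{i+1}$, use Proposition 8 to open all nodes with $\alpha\le\pi-\delta$, if there are any.

This defines chains $\Gamma_t$ for all $t\ge0$, with locally finitely many surgeries. Let $L_t$ be the Lagrangian over $\Gamma_t$.

The paths and their lengths are continuous in $t$. Hence their derivatives are continuous in $L^2$, and $L_t$ is continuous as a varifold and as a current. Estimate (4) holds across surgeries. Away from $S$, the flow is smooth up to each surgery time from both sides, so by (2) it is smooth across it.

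The tangent angle of a rounding grades all the spheres of a chain, up to one common constant. By Hopf's Umlaufsatz, the total turning of a simple arc crossing a disc is determined by its endpoints and end tangents. So the grading continues through each surgery.

Together with §2.2 and Lemma 5, this proves properties 1–3. It remains to prove that there are finitely many surgeries and to identify the limit.

### 5.2 Arcs become straight

A bound on $\int a\kappa^2ds$ alone does not prevent a corner at a centre. We exclude corners with an area identity. Related arguments appear in [N1] and [LO2].

**Lemma 9.** *Let $\gamma^j$ be smooth flows of arcs on $[0,\tau']$, with length at most $\ell_0$ and total curvature at most $K_0$. If their loss of length tends to $0$, then $\operatorname{osc}\theta^j(\cdot,\tau')\to0$.*

*Proof.* For a subsolution $f\ge0$ of the heat equation on the sphere, monotonicity gives
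$$\sup_{t=\tau'}f\le C(\tau')\int_{t=0}f. \tag{9}$$
Taking $f=1$ bounds the lengths below.

Normalise $\theta^j$ by multiples of $2\pi$ and pass to a subsequence. We may then assume that $\theta^j(\cdot,0)\to\theta_\infty$ in $L^1(d\sigma)$, and that $\gamma^j(\cdot,0)$ converges uniformly to a path $c$ of positive constant speed. By (4), $\gamma^j(\cdot,t)\to c$ for every $t$.

Let $\chi\in C_c^\infty(0,1)$. At fixed $\sigma$ we have $\partial_t\theta=(a\kappa)_s+b\kappa$. So (5) gives
$$\Big|\frac d{dt}\int\chi\theta^j\,d\sigma\Big|\le C_\chi\big(|\ell'|^{1/2}+|\ell'|\big).$$
The time integral of the right side tends to $0$. Using the bound on total variation, we get $\theta^j(\cdot,t)\to\theta_\infty$ in $L^1$ for every $t$.

The form $\phi\,dx\wedge dy$ has a primitive $\beta$ on $\mathbb C\setminus S$ that is bounded on bounded sets: take the sum of the forms $\frac12r\,d\psi$ about the centres and add a smooth form. By (1), the pullback of $\phi\,dx\wedge dy$ under the flow is $\theta_\sigma\,d\sigma\wedge dt$. Integrating by parts gives
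$$\int_0^{\tau'}\!\!\int\chi'\theta^j\,d\sigma\,dt=\int_0^{\tau'}\!\!\int\chi'\beta(\partial_t\gamma^j)\,d\sigma\,dt+\Big[\int\chi\,\beta(\partial_\sigma\gamma^j)\,d\sigma\Big]_0^{\tau'}.$$

The first term on the right tends to $0$ by (5). The two boundary integrals have the same limit, because $\partial_\sigma\gamma^j\to c'$ in $L^1$ at both times and $c^{-1}(S)$ has measure zero. Hence $\int\chi'\theta_\infty\,d\sigma=0$ for all $\chi$, so $\theta_\infty$ is constant.

Now apply (9) to $f=(\theta^j-\theta_\infty)^2$. The argument applies to every subsequence, which proves the lemma. ∎

The length $\ell(t)$ is monotone, so its loss on $[t,\infty)$ tends to $0$. Each interval $[t_i-\tau,t_i]$ contains a closed subinterval of length $\tau'=\tau/(2N_1+2)$ with no surgery. Apply Lemma 9 there. The largest oscillation on an arc does not increase under the flow or at pinches. Therefore
$$\max_{\text{arcs}}\operatorname{osc}\theta\to0\quad\text{at time }t_i\text{, before any opening.} \tag{10}$$
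In particular, for large $i$ every arc at time $t_i$ has distinct endpoints and length at least $d_S$.

### 5.3 There are finitely many surgeries

Suppose nodes are opened at infinitely many $t_i$. Fix $\rho<\min(r_0,d_S)/4$. At such a time, let $J$ be the parameter interval of arclength $2\rho$ centred at an opened node. Put the node at the origin, with its bisector as the positive $y$-axis.

By (10), for large $i$ the path $\Gamma_{t_i}(J)$ lies in $\{y\ge2\lambda|x|\}$. Its endpoints satisfy $y-2\lambda|x|\ge2c_1$, where $c_1>0$ depends only on $\delta$ and $\rho$. Put $\tau_1=\frac12\min(\tau,c_1/c_*)$. By (4),
$$\sup_{\sigma}\ \sup_{0\le t\le\tau_1}|\Gamma_{t_i+t}(\sigma)-\Gamma_{t_i}(\sigma)|\to0. \tag{11}$$

So $C_t=\Gamma_{t_i+t}(J)$ stays in $D_{r_0}$ and satisfies the endpoint hypothesis of Lemma 7. For small $t>0$ it lies in the interior of an arc, so it misses the origin. Lemma 7 gives $y\ge c_*t$ up to any first return to the origin, so there is no such return. Thus the midpoint of $J$ moves by at least $c_*\tau_1$. This contradicts (11).

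Hence there are finitely many openings. By §5.1 there are finitely many surgeries in total.

### 5.4 The limit

After the last surgery, the chain consists of a fixed number of arcs with fixed endpoints in $\hat P$. By (10), $\operatorname{osc}\theta\to0$ on each of them. So each projected arc converges in $C^1$ to the segment between its endpoints.

The projection $\hat P\to\mathbb C$ does not increase distances. Hence the length of each lifted arc tends to the distance between its endpoints. Since $\hat P$ is CAT(0), the lifted arc converges to the geodesic between them. The node angles converge as well, because $\psi$ varies along an end by at most $\operatorname{osc}\theta$.

No node is opened at late times $t_i$, so every limiting node angle is at least $\pi-\delta$. A limiting angle less than $\pi$ is an angle formed by three centres. By (8), every limiting angle is therefore at least $\pi$. So the limiting path is a local geodesic in $\hat P$, and hence equals $\Pi$ [BH, II.1.4]. This proves $L_t\to L_\infty$.

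Every arc isotopic to $\gamma_0$ is at least as long as $\Pi$. Roundings of $\Gamma_t$ come arbitrarily close to this length. So the limiting area is the infimum stated in property 4.

If a limiting segment has no centre in its interior, Lemma 2 and the interior estimates for (2) give uniform bounds of all orders. The corresponding sphere then converges smoothly. This completes property 4.

If $L_0$ is stable, $\Pi$ is a lift of $[p,q]$ with no interior cone point. The final chain then has no nodes. So $L_t$ is eventually one embedded sphere, and it converges smoothly to $\mu^{-1}([p,q])$.

Conversely, suppose $L_t$ is eventually one sphere converging smoothly to a special Lagrangian. Then $\Pi$ has no interior cone point, since a smooth limit cannot collapse an orbit. So $\gamma_0$ is homotopic, and hence isotopic, to $[p,q]$. This proves property 5. ∎

## 6. Proof of Proposition B

We force a singularity by an area argument, in the spirit of [LO2]. Place a centre at the origin, and fix small $m,\rho>0$. Choose smooth functions $u^j$ on $[-\rho,\rho]$, equal to $-m|x|$ for $|x|\ge\rho/4$, with
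$$0\le u^j+m|x|\le1/j,\qquad u^j(0)>0,\qquad |u^j_x|\le2m.$$
Let $\gamma^j$ be smooth arcs that contain these graphs and are otherwise independent of $j$.

**Claim.** The first singular times of the $\gamma^j$ tend to $0$.

Otherwise a subsequence is smooth for a fixed time. By pseudolocality, the flows are uniformly smooth near $(\pm\rho,-m\rho)$ for a short time. They are initially straight there. So $u^j(\pm\rho,t)=-m\rho+O(t^2)$, and the slopes there change by $O(t)$.

The subarc in between remains a graph, by the maximum principle for $\theta$. Also $u^j(0,t)>0$, because it misses $S$. Compare it with lines of slope $\pm m$, from above on $[-\rho,\rho]$ and from below on each half. This gives
$$\big|u^j+m|x|\big|\le w:=1/j+Ct^2.$$
The integral of $\phi$ over this strip is $O(w\log(1/w))$.

On the other hand, (2) says that $\phi\,u_t=(\arctan u_x)_x$. So the signed $\phi$-area swept out by time $t$ is $-2t\arctan m+O(t^2)$. Letting $j\to\infty$ and then $t\to0$ gives a contradiction, which proves the claim.

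**(a)** This is a version of Neves's construction [N2]. Take $p=0$, with $q$ on the ray $y=mx$, $x<0$. Let $\gamma^j$ leave $p$ along $y=-2mx$, $x>0$, and make a left U-turn near $x=2\rho$. It then returns along $y=-mx$, follows the graph of $u^j$, and continues straight to $q$.

This arc is simple and has $\operatorname{osc}\theta\le\pi+4m$. It lies in a topological disc containing no centres other than $p$ and $q$, so it is stable. Take $m<\varepsilon/4$ and $j$ large.

**(b)** Choose a nondegenerate triangle of centres $p,q,z$ of least area. It contains no other centre. Put $z=0$, and let the longest side $[p,q]$ be horizontal and above $z$. Let $\gamma^j$ be a graph from $p$ to $q$ that contains the graph of $u^j$ and lies in a small convex neighbourhood of the triangle.

This arc is almost calibrated. It is stable, because the vertical homotopy to $[p,q]$ misses $z$. For large $j$ it becomes singular. Since $\operatorname{osc}\theta$ stays bounded away from $\pi$, Lemma 5 shows that an interior point reaches a centre, which must be $z$. Endpoints of arcs do not move. So without an opening the chain passes through $z$ forever, and cannot converge to $[p,q]$. ∎
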